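\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Cdot}{\dot{\mathcal C}^\infty}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\tBox}{\widetilde\Box}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Schr\"odinger propagator with trapping]{The Schr\"odinger propagator for scattering metrics with trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

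\begin{document}

\begin{abstract}
Hassell and Wunsch proved that the Schr\"odinger propagator of a nontrapping scattering metric is a Legendrian distribution once the factor $e^{ir^2/2t}$ is removed. We show that for every scattering metric it is a microlocally finite series of such distributions, indexed by sojourn time, and we study the convergence of the series.

On surfaces, the propagator is an exponentially convergent Legendrian series if and only if the trapped set is hyperbolic and has negative pressure. In all dimensions the pressure condition is necessary. It is sufficient for a class of flows that includes hyperbolic trapped sets, many partially hyperbolic ones, and nonpositive curvature. For arbitrary trapping, the series converges in $C^\infty$ exactly when the fundamental solution is smooth. This holds if the localized spectral projector for $[E,E+1]$ has squared norm $o(1/\log E)$, and an example shows that $o$ cannot be replaced by $O$.
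\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact manifold with boundary of dimension $n\ge2$, let $x\le1$ be a boundary defining function, and put $r=1/x$. Let $g$ be a scattering metric, written near $\pa X$ as
\[
g=dr^2+r^2h(x,y,dy)
\]
with $h$ smooth up to $x=0$. Let $H=\frac12\Delta+V$, where $\Delta\ge0$ and $V\in x^2C^\infty(X;\RR)$, and set
\[
U(t)=e^{-itH},\qquad W(t)=e^{-ir^2/2t}U(t).
\]
We identify operators with their kernels in $(z,w)$, and localize $w$ by a real function $\phi\in C_c^\infty(X^\circ)$. We write $\Cdot$ for the smooth kernels vanishing to infinite order at $t=0$ and at $x=x(z)=0$.

The main theorem of Hassell and Wunsch \cite{HW1} states that if $g$ is nontrapping, then $W\phi$ lies in the class $I^{3/4,1/4}(L)$ of fibred-scattering Legendrian distributions of \cite{HV}. This means that, modulo $\Cdot$, it is a finite sum of integrals
\begin{equation}\label{leg}
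t^{-n/2}(xt)^{-d/2}\int_{\RR^d}e^{i\Psi(z,w,v)/xt}a(t,z,w,v)\,dv .
\end{equation}
Here $a$ and $\Psi$ are smooth up to $t=x=0$, $a$ is compactly supported in $v$, and $\Psi$ parametrizes the Legendrian $L$ whose points are the geodesics from $w$ to $z$. In the presence of trapping they obtain a parametrix for $U(t)Z$, where $Z$ is microlocalized away from the forward trapped rays. Our purpose is to describe the whole kernel.

On $L$ let $\nu$ be the length of the geodesic minus $r(z)$; at $x=0$ this is the sojourn time. If $g$ is trapping, then $L$ is still smooth but $\nu$ is unbounded. For fixed $z$ and $w$ we may regard a kernel as a function of $\lambda=1/xt$, extended by zero to $\lambda\le0$. Fourier multipliers in $\lambda$ are microlocal cutoffs, since $D_\lambda=-xt^2D_t$ is a fibred-scattering vector field.

\begin{theorem}\label{main}
Let $g$ be any scattering metric. There are $W_k\in I^{3/4,1/4}(L)$, $k\ge0$, with $W_k$ associated to $L\cap\{|\nu-k|\le1\}$ for $k\ge1$, such that
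\begin{equation}\label{series}
W\phi=\sum_{k=0}^\infty W_k\quad\text{modulo }\Cdot ,
\end{equation}
the series converging on test functions. For all $\gamma,\theta\in C_c^\infty(\RR)$,
\[
\gamma(D_\lambda)\theta(t)W\phi\in I^{3/4,1/4}(L),
\]
and modulo $\Cdot$ only finitely many $W_k$ contribute to this kernel. The kernel $W\phi$ itself lies in $I^{3/4,1/4}(L)$ for every $\phi$ if and only if $g$ is nontrapping.
\end{theorem}

With trapping, then, the finite sum of \cite{HW1} must become a series. We say that $W$ is an \emph{exponentially convergent Legendrian series} if each $W\phi$ is a sum of integrals \eqref{leg} whose amplitudes decay exponentially with $\nu$ in every $C^m$ norm, even after multiplication by any power of the norms of the phases (Definition~\ref{def}). Such a description is as precise as that of \cite{HW1}: the series may be differentiated termwise, and the error lies in $\Cdot$.

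Let $\varphi_s$ be the geodesic flow on $S^*X^\circ$, $dq$ the Liouville measure and $K$ the trapped set. Let $J_s=\det(1+d\varphi_s^{\,t}d\varphi_s)^{1/2}$ be the area element of the graph of $\varphi_s$. For large $R$ put
\begin{equation}\label{press}
\cP=\limsup_{k\to\infty}\frac1k\log\int_{\{r(q)\le R,\ r(\varphi_kq)\le R\}}J_k(q)^{1/2}\,dq .
\end{equation}
This number does not depend on $R$, and it is $-\infty$ if $K$ is empty. We call the flow \emph{tame} if for all $R$ and $\epsilon>0$ there is a $C$ such that
\begin{equation}\label{tame}
\sup|Y|\le Ce^{\epsilon T}\big(|Y(0)|+|Y(T)|+\sup|\mathcal DY|\big)
\end{equation}
for every $C^1$ vector field $Y$ along an orbit segment of length $T$ in $\{r\le R\}$. Here $\mathcal DY=d\varphi_s\frac d{ds}(d\varphi_{-s}Y)$. The flow is tame if $K$ is hyperbolic, or partially hyperbolic with a centre of subexponential growth, or if the curvature is nonpositive near the projection of $K$ (Lemma~\ref{examples}).

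\begin{theorem}\label{expo}
\begin{enumerate}
\item If $W$ is an exponentially convergent Legendrian series, then $\cP<0$.
\item If the flow is tame and $\cP<0$, then $W$ is such a series.
\item If $n=2$, then $W$ is such a series if and only if $K$ is hyperbolic (possibly empty) and $\cP<0$.
\end{enumerate}
\end{theorem}

\begin{remark}
For hyperbolic $K$, the volume lemma of Bowen and Ruelle \cite{BR} identifies $\cP$ with the topological pressure $\cP(1/2)$ of \cite{NZ}. On surfaces, $\cP<0$ then means $\dim_HK<2$. The proofs use only \eqref{press}.
\end{remark}

Next we ask when \eqref{series} converges in $C^\infty$, with no assumption on the dynamics. For $\chi\in C_c^\infty(X^\circ)$ let
\[
\tau_\chi(E)=\|\chi\,1_{[E,E+1]}(H)\|^2 .
\]
By Stone's formula, $\tau_\chi(E)$ is at most the supremum of $\|\chi(H-E'-i0)^{-1}\chi\|$ over $E'\in[E,E+1]$.

\begin{theorem}\label{smooth}
For any scattering metric the following are equivalent.
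\begin{itemize}
\item[(a)] The kernel of $U$ is smooth on $(0,\infty)\times X^\circ\times X^\circ$.
\item[(b)] For all $\phi$ and $\epsilon>0$, every derivative of $W_k$ is $O(k^{-\infty})$, uniformly for $\epsilon\le t\le1/\epsilon$ and $\epsilon r\le k$.
\end{itemize}
These conditions hold if $\tau_\chi(E)=o(1/\log E)$ for every $\chi$, and they imply $\tau_\chi(E)\to0$. If $\tau_\chi(E)=O(1/\log E)$ for every $\chi$, then over each compact subset of $X^\circ\times X^\circ$ the kernel is $C^j$ for $t\ge C(j+1)$.
\end{theorem}

Thus whenever the fundamental solution is smooth, it is given at each time $t>0$, up to a Schwartz kernel, by the geodesics with sojourn time at most $\epsilon r$. The logarithmic threshold is optimal.

\begin{theorem}\label{neck}
Let $a>0$, $V=0$, and $g=d\varrho^2+f(\varrho)^2g_{S^{n-1}}$ on $\RR\times S^{n-1}$. Suppose that $f$ is smooth and even, $f'>0$ on $(0,\infty)$, $f=|\varrho|$ for large $|\varrho|$, and
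\[
f(\varrho)^{-2}=1-\exp(-|\varrho|^{-a})\quad\text{near }\varrho=0 .
\]
If $a<1$, then $\tau_\chi(E)=o(1/\log E)$ and the kernel of $U(t)$ is smooth for all $t\ne0$. If $a\ge1$, it is smooth for no $t$. If $a=1$, then $\tau_\chi(E)=O(1/\log E)$, and the number of derivatives gained locally by $U(t)$ is, for large $t$, bounded above and below by positive multiples of $t$.
\end{theorem}

All these metrics have the same trapped set and the same Taylor series along it. For $n=2$ that set is one closed geodesic with its two orientations.

Two questions remain open. For $n\ge3$ we do not know whether tameness is necessary in Theorem~\ref{expo}(2). We also do not know whether (a) implies $\tau_\chi=o(1/\log E)$.

\medskip
The description in \cite{HW1} was extended in \cite{HW2}, for nontrapping metrics, to the case where both variables go to infinity; here $w$ stays in a compact set, as in \cite{HW1}. Ito and Nakamura \cite{IN} characterized singularities at nontrapped points for a wider class of metrics. Doi \cite{Doi} confined the singularities of the kernel to the trapped rays.

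The closest result to Theorems \ref{smooth} and \ref{neck} is due to Taira \cite{Ta}. He proved smoothness, for more general ends than ours, when the resolvent continues with polynomial bounds to a region of depth $E^\delta$. That hypothesis forces $\tau_\chi$ to decay like a power of $E$. He also gave a nonsmooth example, using a stable closed geodesic. The threshold $o(1/\log E)$ has an abstract counterpart in Pazy's criterion for differentiable semigroups \cite[\S2.4]{Pa}. Resolvent estimates for degenerate necks are studied in \cite{CW,Ch}.

The closest result to Theorem~\ref{expo} is due to Ingremeau \cite{In}. He wrote distorted plane waves as convergent sums of Lagrangian states, assuming hyperbolicity, $\cP(1/2)<0$ and a transversality condition. His proof, like the Strichartz estimates of \cite{BGH}, builds on the work of Nonnenmacher and Zworski \cite{NZ}. We need neither transversality nor uniform hyperbolicity, and we prove a converse. Formula \eqref{press} is modelled on Kozlovski's formula for entropy \cite{Ko}.

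We obtain the propagator from the wave kernel by Kannai's transform \cite{Ka}. At infinity we use Friedlander's conformal compactification \cite{Fr}, as S\'a Barreto and Wunsch did for the radiation field \cite{SW}. In the interior, sums over all geodesics go back to Colin de Verdi\`ere's work on the heat kernel at complex times \cite{CdV}. Lemma~\ref{restart} is a microlocal version of the Lax--Phillips semigroup property \cite{LP}.

\section{Legendrian distributions and wave kernels}

Throughout, $w$ lies in a compact set and $0<t\le t_0$, with $t_0$ arbitrary. For large $r$, unit speed geodesics satisfy
\begin{equation}\label{convex}
\ddot r=(1-\dot r^2)\big(r^{-1}+O(r^{-2})\big).
\end{equation}
We always take $R$ large, with $\supp\phi\subset\{r<R\}$. A geodesic which leaves $\{r\le R\}$ then never returns. Given $R'>R$, a long segment in $\{r\le R'\}$ lies in $\{r\le R\}$ apart from end pieces of bounded length. This shows that $\cP$ is independent of $R$.

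\subsection{Legendrian series}
For large $\nu$ the phase in \eqref{leg} can be written
\begin{equation}\label{Psi}
\Psi=\psi+x\psi^2/2,\qquad\text{that is,}\qquad \Psi/x=\big((r+\psi)^2-r^2\big)/2,
\end{equation}
where the critical value of $\psi$ in $v$ is $\nu$. Put $[\psi]_m=1+\|\psi\|_{C^m}+\delta^{-1}$, where $\delta$ is the minimum of $|d\pa_{v_1}\psi\wedge\dots\wedge d\pa_{v_d}\psi|$ on $\{\pa_v\psi=0\}\cap\supp a$.

\begin{definition}\label{def}
$W$ is an \emph{exponentially convergent Legendrian series} if each $W\phi$ is, modulo $I^{3/4,1/4}(L)$, a sum of integrals \eqref{leg}, \eqref{Psi} with data $\psi_j,a_j$ and $d_j\le2n$, such that:
\begin{itemize}
\item $\psi_j$ is defined on one of finitely many coordinate boxes in $(z,w,v)$, and $a_j$ is supported in a fixed smaller box;
\item $|\psi_j-k_j|\le C$ on $\supp a_j$, where $k_j\to\infty$;
\item for some $c>0$ and every $m$, $\ \sum_je^{ck_j}\|a_j\|_{C^m}[\psi_j]_m^m<\infty$.
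\end{itemize}
\end{definition}

\subsection{The Kannai transform}
Let $\Box=\pa_s^2+2H$ and $\Lambda=\max(2H,1)^{1/2}$. An operator is \emph{smoothing} if it is bounded $H^{-N}\to H^N$ for all $N$. The metric has bounded geometry, so Sobolev embedding is uniform.

We use two standard facts from the functional calculus. First, modulo smoothing operators, $\Lambda$ is a properly supported pseudodifferential operator with principal symbol $|\zeta|_g$. Second, for $\chi\in C_c^\infty(X^\circ)$, $0<a<b$ and $c>1$,
\begin{equation}\label{freq}
1_{[a\lambda,b\lambda]}(\Lambda)\,\chi\,\big(1-1_{[a\lambda/c,\,cb\lambda]}(\Lambda)\big)=O(\lambda^{-\infty}):H^{-N}\to H^N .
\end{equation}

Call a family $F(s)$ \emph{negligible} if $\|\pa_s^jF(s)\|_{H^{-N}\to H^N}\le C_{jN}\langle s\rangle^M$ with $M$ independent of $j$ and $N$. Define
\[
\cK[u](t)=(2\pi it)^{-1/2}\int e^{is^2/2t}u(s)\,ds,\qquad\text{so that}\qquad(D_t+H)\cK[u]=\tfrac12\cK[\Box u].
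\]

\begin{lemma}\label{duhamel}
\textup{(i)} If $F$ is negligible and vanishes for $|s|\le cr$, then $\cK[F]\in\Cdot$. If it vanishes for $|s|\le r+k-1$, then all derivatives of $\cK[F]$ are $O(((r+k)/t)^{-\infty})$.

\textup{(ii)} Let $\tilde u(0)=\phi$. Suppose that for each test function $f$, all derivatives of $\tilde u(s)f$ are $O(\langle s\rangle^M)$ in $L^2$. If $\Box\tilde u$ is negligible and vanishes for $|s|\le cr$, then $U\phi-\cK[\tilde u]\in\Cdot$.
\end{lemma}

\begin{proof}
For (i), integrate by parts with $(t/is)\pa_s$. In (ii), $\cK[\tilde u]$ has initial value $\phi$ and solves the Schr\"odinger equation up to $\Cdot$. The conclusion follows from Duhamel's formula, because $U(t)$ preserves Schwartz functions locally uniformly in $t$. That fact does not require nontrapping; see \cite[\S4.5]{HW1}.
\end{proof}

From now on $\nu=|s|-r$. Fix a smooth $\beta_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $k\ge1$ put $\beta_k(\nu)=\beta_0(\nu-k)-\beta_0(\nu-k+1)$. Negative eigenvalues of $H$ make waves grow exponentially, but not where $\nu$ is bounded.

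\begin{lemma}\label{energy}
There is an $M$ such that, for all $k$ and all $N\in\mathbb Z$, solutions of $\Box u=0$ satisfy
\[
\|\beta_0(\nu-k)u(s)\|_{H^N}\le C_{kN}\langle s\rangle^M\big(\|u(0)\|_{H^{N+3}}+\|u'(0)\|_{H^{N+3}}\big).
\]
\end{lemma}

\begin{proof}
For large $s$ let $e(s)=\int_{r\ge s-k-2}(|\pa_su|^2+|\nabla u|^2+s^{-2}|u|^2)\,dg$. The boundary of this region is null and energy flows out through it. Inside it $|V|\le Cs^{-2}$. Hence $e'\le C'e/s$ with $C'$ independent of $k$, which gives the case $N=0$. For other $N$, apply this to $(c+2H)^ju$ with $j\in\mathbb Z$ and $c$ large. Then use elliptic regularity if $j>0$ and the locality of $H$ if $j<0$.
\end{proof}

\subsection{The wave kernel at infinity}\label{scri}
Let $s>0$. In the coordinates $(\nu,x,y)$ we have $\pa_r=-\pa_\nu-x^2\pa_x$. Therefore
\[
\tBox=x^{-(n+3)/2}\,\Box\,x^{(n-1)/2}=-2\pa_x\pa_\nu-x^2\pa_x^2+\Delta_h+\text{lower order terms}
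\]
is smooth up to $x=0$. It is formally self-adjoint for the smooth density $x^{n+1}ds\,dg$. It is strictly hyperbolic with respect to $s-\tilde r$, if $|d\tilde r|<1$ and $\tilde r=r+1/r$ near $\pa X$. Extend $\tBox$ with these properties, and with real coefficients independent of $\nu$, to $\RR\times\tilde X$, where $\tilde X$ is the double of $X$. By uniqueness, a forward solution for $\Box$ with compactly supported source is $x^{(n-1)/2}$ times the restriction of a forward solution for $\tBox$.

In $x>0$, the bicharacteristics of $\tBox$ of unit frequency are the geodesics, with parameter $d\varsigma=x^2ds$. After a geodesic leaves $\{r\le R\}$, \eqref{convex} shows that $r^2(1-\dot r^2)$ stays bounded and that $r$ grows linearly. So $\dot\nu=1-\dot r=O(r^{-2})$, and the components of the covector in the coordinates $(\nu,x,y)$ stay bounded. Thus:
\begin{equation}\label{exit}
\begin{gathered}
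\text{after leaving $\{r\le R\}$, a bicharacteristic reaches $x=0$}\\
\text{with bounded increments of $\varsigma$ and $\nu$.}
\end{gathered}
\end{equation}
It crosses $x=0$ transversally. All such crossings are outward, so it does not come back.

Let $\cL$ be the union of the bicharacteristics issuing from $S^*X^\circ$ at $s=0$, continued a little into $x<0$, with the initial point $q$ recorded. It is a Legendrian in the $1$-jet bundle of $\tilde X\times X^\circ$, with $\nu$ as the value coordinate, and $(q,\varsigma)$ are coordinates on it. By \eqref{exit}, $\nu$ is proper on the part where $w$ is bounded and $s\ge\epsilon$. If $\psi$ parametrizes $\cL$, then \eqref{Psi} parametrizes $L$, since $r+\psi$ is the length on the critical set.

By \cite{DH} and \cite[\S25.2, \S26.1]{Ho}, the kernel $x^{-(n-1)/2}\cos(s\sqrt{2H})$ extends across $x=0$ as a Lagrangian distribution. For $s\ge\epsilon$ and $\nu\le C$ it is, modulo a smooth function, the real part of a finite sum of integrals
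\begin{equation}\label{lag}
u'=\int_1^\infty\!\!\int_{\RR^d}e^{i\lambda(\psi(z,w,v)-\nu)}b(\nu,z,w,v,\lambda)\,dv\,d\lambda .
\end{equation}
Here $\psi$ parametrizes $\cL$ and $b$ is classical of order $\mu=(n-1+d)/2$. The principal symbol $\sigma_0$ of the positive frequency part solves the homogeneous transport equation. At unit frequency, $|\sigma_0|$ is $|dq\,d\varsigma|^{1/2}$ times a smooth positive function of $q$.

\begin{lemma}\label{transform}
In \eqref{lag} suppose that $|\nu-k|+|\psi-k|\le C$ and that $r+\nu$ and $r+\psi$ are at least $cr$ on $\supp b$. Then $e^{-ir^2/2t}\cK[x^{(n-1)/2}u']$ has the form \eqref{leg}, \eqref{Psi}. At $t=0$, its amplitude $a$ is a nonzero constant times $(1+x\psi)^\mu$ times the leading coefficient of $b$ at $\nu=\psi$. Also $\cK[x^{(n-1)/2}\overline{u'}]\in\Cdot$. The seminorms of $a$, and of this last kernel, are bounded by seminorms of $b$ times polynomials in seminorms of $\psi$.
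\end{lemma}

\begin{proof}
Put $l=r+\psi$, $\hbar=t/l$, $\nu=\psi+\nu'$ and $\lambda=\lambda'/\hbar$. The total phase is
\[
\frac{l^2-r^2}{2t}+\frac1\hbar\Big(\nu'(1-\lambda')+\frac{\nu'^2}{2l}\Big).
\]
The $\nu'$-derivative of the bracket is $s/l-\lambda'$, and $s/l$ lies in a compact subset of $(0,\infty)$. So negative frequencies, and small or large $\lambda'$, contribute $O(\hbar^\infty)$. The bracket is a quadratic form in $(\nu',\lambda'-1)$ whose Hessian has determinant $-1$. By stationary phase, the integral in $(\nu,\lambda)$ is $e^{i\Psi/xt}\hbar^{-\mu}$ times a smooth function of $(\hbar,1/l,z,w,v)$. Finally, $1/l=x/(1+x\psi)$ and $\hbar=xt/(1+x\psi)$ are smooth, and
\[
t^{-1/2}x^{(n-1)/2}\hbar^{-\mu}=t^{-n/2}(xt)^{-d/2}(1+x\psi)^\mu .\qedhere
\]
\end{proof}

\begin{lemma}\label{out}
Let $Z$ be a compactly supported pseudodifferential operator such that no point of $\WF'(Z)$ is forward trapped. For $s\ge0$, $e^{-is\Lambda}Z$ is the sum of a negligible family and a kernel supported in $\nu\le k_0$, for some $k_0$. If the forward geodesics from $\WF'(Z)$ miss $\supp\chi$, then $\chi e^{-is\Lambda}Z$ is negligible for $s\ge0$.
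\end{lemma}

\begin{proof}
Let $Z_1$ be compactly supported and equal to $\Lambda Z$ modulo smoothing operators. Solve $\Box u=0$ with $u(0)=Z$ and $u'(0)=-iZ_1$. The singularities of the extension of $x^{-(n-1)/2}u$ lie on the forward flowout of $\WF'(Z)$. By compactness and \eqref{exit}, $\nu<k_0-1$ there for some $k_0$.

Put $G=\beta_0(\nu-k_0+1)u$. Then $\Box G$ is negligible. So is $(\Lambda^2-2H)G$, by Lemma~\ref{energy}, since $\Lambda^2-2H$ is smoothing. Duhamel's formula for $\pa_s^2+\Lambda^2$ now shows that $G-e^{-is\Lambda}Z$ is negligible. The last assertion follows from this for large $s$, and from propagation of singularities for bounded $s$.
\end{proof}

\section{Geometry of long geodesics}

\subsection{Tame flows}

\begin{lemma}\label{examples}
The flow is tame in each of the following cases.
\begin{enumerate}
\item Over $K$ there is a continuous invariant splitting $E^s\oplus E^0\oplus E^u$ of $T(S^*X^\circ)$, with $E^s$ and $E^u$ uniformly contracted and expanded, and with $\|d\varphi_s|_{E^0}\|\le C_\epsilon e^{\epsilon|s|}$ for all $\epsilon>0$.
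\item The sectional curvature is nonpositive near the projection of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show, for small $\epsilon>0$, that
\[
\sup|Y|\le C\big(|Y(0)|+|Y(T)|+\sup|(\mathcal D+\epsilon)Y|\big),
\]
and then to apply this to $e^{-\epsilon s}Y$. If the estimate fails, there is a sequence with $\sup|Y|=1$ along which the bracket tends to zero. By Gronwall's inequality, the distance from the maximum point to each end tends to infinity. In the limit we obtain $Y_0\ne0$ over $K$ with $|d\varphi_sY_0|\le Ce^{\epsilon s}$ for all $s\in\RR$. Letting $s\to+\infty$ shows that the $E^u$ component vanishes. Letting $s\to-\infty$ shows that the other two vanish. This is a contradiction.

(2) After end pieces of bounded length are removed, the segment lies where the curvature is nonpositive. Let $m=\sup|Y|$, let $b$ be the bracket in \eqref{tame}, and assume $T\ge1$. The component of $Y$ along the flow is $O(Tb)$. The normal components satisfy $Y_1'=Y_2+O(b)$ and $Y_2'=-\mathrm{Rm}(Y_1,\dot\gamma)\dot\gamma+O(b)$. Integrating $\langle Y_1,Y_2\rangle'$ gives $\int|Y_2|^2\le C(b^2+Tbm)$. Hence $m\le CT(b+\sqrt{bm})$, and so $m\le CT^2b$.
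\end{proof}

\subsection{The graph of the flow}
For the rest of this section the flow is tame. A quantity attached to geodesics of length, or sojourn time, $k$ is \emph{subexponential} if it is $O(e^{\epsilon k})$ for every $\epsilon>0$. A family of functions is \emph{tame} if each of its derivatives is subexponential. These classes are closed under products, compositions and sums of $O(k)$ terms. We work in fixed finite atlases. Let $\Gamma_k$ be the graph of $\varphi_k$. Each of its tangent planes has slope at most a fixed $C_0$ over some coordinate plane.

\begin{lemma}\label{graph}
Suppose that $q_0$ and $\varphi_kq_0$ lie in $\{r\le R\}$, and that $\Gamma_k$ has slope at most $C_0$ at this point over a coordinate plane with coordinates $\xi$. Then $\Gamma_k$ contains a graph of slope at most $2C_0$ over a $\xi$-ball of radius $\delta_k$, where $1/\delta_k$ is subexponential. On this ball $\log J_k(q)$ and $\varphi_sq$, $0\le s\le k$, are tame functions of $\xi$.
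\end{lemma}

\begin{proof}
For a sequence $Y_0,\dots,Y_k$ of vectors along the orbit put $(DY)_j=Y_j-d\varphi_1Y_{j-1}$. Interpolating between integer times, we get from \eqref{tame}
\begin{equation}\label{disc}
\max|Y_j|\le e^{o(k)}\big(|Y_0|+|Y_k|+\max|(DY)_j|\big).
\end{equation}
The flow preserves the nondegenerate bilinear form $\alpha\otimes\alpha+d\alpha$, where $\alpha$ is the contact form. With respect to it, the transpose of $D$ is $-d\varphi_{-1}D$, acting on sequences of one step more that vanish at both ends. By \eqref{disc} the transpose has a subexponentially bounded left inverse. Hence $D$ has a right inverse of subexponential norm.

Let $q_j(\xi)=\varphi_jq(\xi)$, and consider a point where the slope is at most $2C_0$. Differentiating $q_j=\varphi_1q_{j-1}$ shows that $Y_j=\pa_\xi^\beta q_j$ solves $DY=F$, where $F$ is a polynomial, with bounded coefficients, in derivatives of lower order. By induction $F$ is subexponential. Choose a subexponential $Y'$ with $DY'=F$.

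The pair of end values of $Y-Y'$ is tangent to $\Gamma_k$, so it is bounded by a constant times its $\xi$-components. These are subexponential, because the $\xi$-components of $(Y_0,Y_k)$ are $0$ or $1$. By \eqref{disc}, $Y-Y'$ is subexponential, and hence so is $Y$. In particular the second derivatives are subexponential. By continuity, the slope therefore stays below $2C_0$ on a ball of radius $e^{-o(k)}$. The orbits involved remain in $\{r\le R+1\}$ by convexity.

Finally, $J_{j+1}/J_j$ is the Jacobian of $\mathrm{id}\times\varphi_1$ on the tangent plane of $\Gamma_j$. This is a fixed smooth positive function on a Grassmann bundle. The tangent plane is a tame function of graph coordinates on $\Gamma_j$, by the above with $j$ in place of $k$. Those coordinates are components of $(q,q_j)$, so they are tame functions of $\xi$. Summing logarithms over $j<k$ finishes the proof.
\end{proof}

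\subsection{The Legendrian $\cL$}
Fix a small $\epsilon_1>0$. Let $\cL_1$ be the part of $\cL$ where $w\in\supp\phi$, $s\ge\epsilon_1$ and $x\ge-\epsilon_1$; the condition on $s$ is void in $x\le0$. Let $dA$ be the area element of $\cL$ in the jet bundle, and define $\omega$ by $|\sigma_0|=\omega\,dA^{1/2}$.

\begin{lemma}\label{Ltame}
Near each point of $\cL_1$ with $|\nu-k|\le1$, $\cL$ is a tame graph over a ball of radius $e^{-o(k)}$ in any coordinate plane over which it has bounded slope. In these charts $\log\omega$ is tame. If a function supported in $\cL_1$ is tame, then so is its integral $\int^\varsigma$ along bicharacteristics. For every $c<-\cP$,
\begin{equation}\label{mass}
\int_{|\nu-k|\le2}\omega\,dA\le Ce^{-ck},
\end{equation}
the integral being taken over a small neighbourhood of $\cL_1$.
\end{lemma}

\begin{proof}
Let $T=k-C_1$ with $C_1$ a large fixed integer. By \eqref{exit}, the geodesic is still in $\{r\le R\}$ at time $T$, and it reaches the given point after a further bounded parameter time. So $\cL$ is locally the image of $\Gamma_T\times(\text{a bounded interval})$ under the flow of $\tBox$. Up to translation in $\nu$, this map is a fixed immersion restricted to a compact set.

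Lemma~\ref{graph} now gives the charts. It also shows that $\omega$ is $J_T^{-1/2}$ times a factor which is bounded above and below and is tame. Since $dA\asymp J_T\,dq\,d\varsigma$, \eqref{mass} follows from \eqref{press}. An integral along a bicharacteristic splits into the part $0\le s\le T$ and a part of bounded parameter length. Both are tame, by the tameness of $\varphi_sq$.
\end{proof}

\section{Propagator (general case)}

Here we prove Theorem~\ref{main}. Let $u=\cos(s\sqrt{2H})\phi$ and $u_+=\cos(s\Lambda)\phi$. Define
\[
U_0=\cK[\beta_0u],\qquad U_k=\cK[\beta_ku_+]\quad(k\ge1),\qquad W_k=e^{-ir^2/2t}U_k .
\]
The difference $u-u_+$ involves only the spectrum of $2H$ below $1$. By Lemma~\ref{energy}, it is negligible wherever $\nu$ is bounded above.

\subsection{Step 1 --- near the diagonal}
For small $|s|$, Hadamard's parametrix \cite[\S17.4]{Ho} gives
\[
u=\sum_{j\le J}u_j(z,w)\,|s|\,\chi_+^{j-(n+1)/2}\big(s^2-d(z,w)^2\big)+R_J .
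\]
The remainder is $C^N$ and vanishes to order $N$ at $s=0$, where $N\to\infty$ with $J$. Multiply by an even cutoff in $s$. In the variable $s^2/2$, $\cK$ is $t^{-1/2}$ times a Fourier transform evaluated at $-1/t$. So the $j$th term gives $t^{j-n/2}e^{id(z,w)^2/2t}$ times a smooth function. The remainder gives $O(t^{N'})$ in $C^{N'}$, with $N'\to\infty$. Thus this part of $W_0$ has the form \eqref{leg} with no variables $v$.

\subsection{Step 2 --- away from the diagonal}
By Lemma~\ref{duhamel}(i) we may replace $u_+$ by $u$ in each $U_k$. On what remains of the support of $\beta_ku$, we have $|s|\ge\epsilon$ and $\nu$ bounded. So \eqref{lag} and Lemma~\ref{transform} apply. They show that $W_k\in I^{3/4,1/4}(L)$. Its symbol is $\beta_k(\nu)\phi(w)$ times a nowhere vanishing symbol independent of $k$.

\subsection{Exact solution}
Put $\tilde u=\beta_0u+(1-\beta_0)u_+$. Then
\[
\Box\tilde u=[\Box,\beta_0](u-u_+)+(1-\beta_0)(2H-\Lambda^2)u_+
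\]
is negligible and vanishes for $|s|\le r$. By Lemma~\ref{duhamel}(ii), $U\phi-\cK[\tilde u]\in\Cdot$. For a test function $f$, all derivatives of $u_+f$ are bounded. So $U_kf=O(k^{-\infty})$ in the Schwartz topology, and $\sum U_kf=\cK[\tilde u]f$. This proves \eqref{series}.

\subsection{Microlocal finiteness}\label{micro}
Let $B=\gamma(D_\lambda)\theta(t)$ and $\lambda=1/xt$. It is $\theta$ followed by convolution in $\lambda$ with a Schwartz function $\check\gamma$, so it preserves $\Cdot$. Applied to \eqref{leg}, it replaces $a$ by
\[
\int\check\gamma(\mu)e^{-i\mu\Psi}(1-xt\mu)^{(n+d)/2}(\theta a)\Big(\frac t{1-xt\mu},z,w,v\Big)\,d\mu .
\]
The region $|\mu|\ge\lambda/2$ contributes an element of $\Cdot$. The rest is a smooth amplitude, equal to $\gamma(\Psi)\theta a$ where $xt=0$. Thus $B$ preserves $I^{3/4,1/4}(L)$.

Suppose that $\Psi\ge1$ lies at distance at least $1$ from $\supp\gamma$. Taylor expansion in $xt\mu$ produces only derivatives of $\gamma$ at $\Psi$, and these vanish. Integration by parts in $\mu$ gains powers of $\Psi$. So the new amplitude is $O((\lambda\Psi)^{-\infty})$ with all derivatives.

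Now put $\Sigma=\nu+x\nu^2/2$. The tail of the series is
\[
\sum_{k>k_1}W_k=2(2\pi it)^{-1/2}\int_0^\infty e^{i\lambda\Sigma}\big(1-\beta_0(\nu-k_1)\big)u_+\,ds ,
\]
and $\Sigma\ge k_1$ on the support. For large $k_1$, the same calculation shows that $B(t^{-1/2}e^{i\lambda\Sigma})$ is $O((\lambda\Sigma)^{-\infty})$ with all derivatives. Also $s\le C\lambda\Sigma$. Write $u_+=(-\pa_s^2)^N\Lambda^{-2N}u_+$, where $\Lambda^{-2N}u_+$ has as many bounded derivatives as we wish, and integrate by parts. It follows that $B$ maps the tail into $\Cdot$.

If $g$ is nontrapping, Lemma~\ref{out} with $Z=\phi$ shows that the tail itself lies in $\Cdot$ for large $k_1$. So $W\phi\in I^{3/4,1/4}(L)$. If $g$ is trapping and $\phi=1$ on a large set, then the symbol of $BW\phi$ is nonzero for cutoffs $\gamma$ supported arbitrarily far out. This is impossible for a finite sum of integrals \eqref{leg}. Theorem~\ref{main} is proved.

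\section{Propagator (exponentially convergent case)}

We first prove Theorem~\ref{expo}(2). Assume that the flow is tame and fix $0<c<-\cP$. We solve the transport equations for $\tBox$ on all of $\cL$, keeping track of constants.

\subsection{Step 1 --- charts}
Choose $\delta_k$ decreasing, with $\delta_{k+1}\ge\delta_k/2$ and $1/\delta_k$ subexponential, and small compared with the radii and derivative bounds of Lemma~\ref{Ltame}. Cover $\cL_1$, with bounded overlap, by intrinsic balls $B_\alpha$ of radius $\delta_{k_\alpha}$, where $|\nu-k_\alpha|\le1$ on $B_\alpha$. Take a tame partition of unity subordinate to this cover. On $B_\alpha$ we have $\omega\asymp\omega_\alpha$ for a constant $\omega_\alpha$. By \eqref{mass}, applied with a slightly larger $c$,
\begin{equation}\label{sum}
\sum_\alpha e^{ck_\alpha}\omega_\alpha M_\alpha<\infty\quad\text{for every subexponential family }M_\alpha .
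\end{equation}

By compactness of the Lagrangian Grassmannian, the coordinates $(z,w)$ can be split as $(y',y'')$ so that $\cL$ has bounded slope on $B_\alpha$ over the coordinates $(y'',v)$, where $v$ is dual to $y'$. Then $B_\alpha$ is parametrized by
\[
\psi_\alpha=v\cdot y'+S_\alpha(y'',v),\qquad v\in\RR^{d_\alpha}.
\]
Here $S_\alpha$ is tame and has bounded second derivatives. Let $\vartheta_\alpha(\nu,z,w)$ be a cutoff of fixed small size, equal to $1$ near the projection of $B_\alpha$.

Let $\mathcal T$ be the Fr\'echet space of families $(b_\alpha)$, supported in $\overline{B_\alpha}\cap\cL_1$, such that $b_\alpha/\omega_\alpha$ is tame. Let $\cR$ be the space of smooth functions supported in $s\ge\epsilon_1/2$, $\nu\ge-C$, all of whose derivatives are $O(e^{-c\nu})$. Let $\cI^m$ consist of elements of $\cR$ plus sums
\begin{equation}\label{Im}
\sum_\alpha\vartheta_\alpha\int_1^\infty\!\!\int e^{i\lambda(\psi_\alpha-\nu)}\lambda^{m+d_\alpha/2}b_\alpha(y'',v,\lambda^{-1})\,dv\,d\lambda ,
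\end{equation}
where $b$ is a smooth $\mathcal T$-valued function of $\lambda^{-1}\in[0,1]$ which vanishes for $\lambda\le2$. The sum is locally finite, so it is a Lagrangian distribution. Let $\sigma(u')$ denote its principal symbol at unit frequency divided by $\sigma_0$.

\subsection{Step 2 --- symbol calculus}

\begin{lemma}\label{calc}
\begin{enumerate}
\item $\sigma$ maps $\cI^m$ onto the tame functions supported in $\cL_1$, with kernel $\cI^{m-1}$.
\item $\tBox\,\cI^m\subset\cI^{m+1}$, and $\sigma(\tBox u')=c_0\pa_\varsigma\sigma(u')$ with a constant $c_0\ne0$.
\item Asymptotic sums exist in these classes, and $\bigcap_m\cI^m=\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Asymptotic sums exist by Borel's lemma in the Fr\'echet space $\mathcal T$. The integral in \eqref{Im} converges absolutely, with any given number of derivatives, when $m$ is negative enough. With \eqref{sum} this gives (3).

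For a single term, (1) and (2) are standard \cite[\S25.1, Theorem 25.2.4]{Ho}. Their proofs use two operations, whose uniformity we check.

First, suppose that an amplitude depends also on $(\nu,y')$. Expand it in $\psi_\alpha-\nu$ and $\pa_v\psi_\alpha=y'+\pa_vS_\alpha$, which are coordinates transversal to the critical set. Then integrate by parts in $\lambda$ and $v$. All coefficients and remainders are linear in derivatives of the amplitude and polynomial in derivatives of $S_\alpha$, so tameness is preserved. The principal symbol of $\tBox$ vanishes on $\cL$, and $\sigma_0$ solves the homogeneous transport equation. This gives (2).

Second, suppose that $b_\alpha$ is supported in $B_\alpha\cap B_\beta$, and that we wish to write the term in the chart $\beta$. Take the Fourier transform in the variables $(\nu,y')$ of that chart. The resulting phase is tame. Its Hessian at the critical point has bounded entries. Its determinant is, up to bounded factors, the Jacobian of the transition between the two charts. That Jacobian is bounded below because both slopes are bounded.

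By the choice of $\delta_k$, the critical point is unique near the support, and the gradient is bounded below there by a multiple of the distance to it. Elsewhere, integration by parts in $(\lambda,v)$ costs only powers of $1/\delta_k$. So stationary phase \cite[Theorems 7.7.5, 7.7.6]{Ho} gives a new amplitude whose terms are differential operators with tame coefficients applied to $b_\alpha$. The remainders are $\omega_\alpha$ times tame functions, and $\omega_\alpha\asymp\omega_\beta$. In both operations, the smooth errors add up to an element of $\cR$ by \eqref{sum}.

The contribution of $b_\alpha$ to $\sigma$ is $b_\alpha(\cdot,0)/\omega_\alpha$ times a tame factor with tame reciprocal. So $\sigma(u')$ is tame, and the partition of unity shows that $\sigma$ is onto. Suppose that $\sigma(u')=0$. Split each $b_\alpha$ by the partition of unity, and transfer the piece supported in $B_\beta$ to the chart $\beta$. Each chart receives a bounded number of pieces, and their leading amplitudes add up to zero. Thus $u'\in\cI^{m-1}$.
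\end{proof}

\subsection{Step 3 --- transport}
Let $\vartheta(s)$ increase from $0$ to $1$ on $[\epsilon_1,2\epsilon_1]$. With $u$ as in Section~4 and $m=(n-1)/2$, we have
\[
x^{-(n+3)/2}[\Box,\vartheta]u=2\Re F_0,\qquad F_0\in\cI^{m+1}.
\]
Suppose that $F_j\in\cI^{m+1-j}$ is given. By Lemma~\ref{Ltame}, the function $c_0^{-1}\int^\varsigma\sigma(F_j)$ is tame. Cut it off in $-\epsilon_1\le x\le-\epsilon_1/2$, and choose $u_j\in\cI^{m-j}$ with the resulting symbol. The symbol of $F_j-\tBox u_j$ is then supported in $x\le-\epsilon_1/2$. It is therefore the symbol of an element of $\cI^{m+1-j}$ which vanishes in $x\ge0$. By Lemma~\ref{calc},
\[
F_j-\tBox u_j=F_{j+1}\quad\text{in }x\ge0,\qquad F_{j+1}\in\cI^{m-j}.
\]
An asymptotic sum $u'\in\cI^m$ of the $u_j$ thus has the following property: in $x\ge0$, all derivatives of $\tBox u'-F_0$ are $O(e^{-c\nu})$.

\subsection{Exact solution}
Let $\tilde u$ be the even extension in $s$ of
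\[
(1-\vartheta)u+2x^{(n-1)/2}\Re u'.
\]
Then $\Box\tilde u$ is negligible and vanishes for $|s|\le c'r$. Since $|d_w\psi_\alpha|=1$ on the critical set, pairing $u'$ with a test function in $w$ gives a smooth function decaying exponentially in $\nu$. So Lemma~\ref{duhamel}(ii) applies, and $U\phi-\cK[\tilde u]\in\Cdot$.

The first term of $\tilde u$ was treated in Section~4. Apply Lemma~\ref{transform} to each term of \eqref{Im}. We obtain integrals \eqref{leg} in which $a_\alpha/\omega_\alpha$ is tame. The errors are summable in $\Cdot$ by \eqref{sum}. Extend $S_\alpha$ to the whole coordinate box by a cutoff at scale $\delta_{k_\alpha}$. Then each $[\psi_\alpha]_m$ is subexponential, and \eqref{sum} is the condition of Definition~\ref{def}. This proves Theorem~\ref{expo}(2).

\subsection{The converse}
Now let $g$ be arbitrary, and suppose that $W$ is an exponentially convergent Legendrian series. Take $\phi=1$ on $\{r\le R+1\}$, and apply $B$ from \S\ref{micro} with $\theta(0)=1$. By the calculation there and the summability in Definition~\ref{def}, all but finitely many terms add up to an element of $\Cdot$. Hence, for large $\nu$, the symbol of $W\phi$ is the locally finite sum of the symbols of the terms.

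We compare symbols where both $z$ and $w$ lie in $\{r\le R+1\}$. There $dA\asymp J_s\,dq\,ds$. By Lemma~\ref{transform}, the symbol of $W\phi$ has modulus at least a constant times $|dq\,ds|^{1/2}\asymp J_s^{-1/2}dA^{1/2}$. The symbol of the $j$th term has modulus at most $C|a_j|\,\delta(\pa_v\psi_j)^{1/2}$.

Let $C_j$ be the critical set of $\psi_j$ within $\supp a_j$. It carries three densities: Hausdorff measure, $\delta(\pa_v\psi_j)$, and the pullback of $dA$. By the definition of $[\psi_j]_2$, their ratios are at most $C[\psi_j]_2^C$. By the implicit function theorem at scale $[\psi_j]_3^{-C}$, the total measure of $C_j$ is at most $C[\psi_j]_3^C$. So for large $s$,
\[
J_s^{-1/2}\le C\sum_{|k_j-s|\le C}\|a_j\|_\infty[\psi_j]_3^C\,1_{C_j}.
\]
Integrating against $dA$ over $k\le s\le k+1$ shows that the integral in \eqref{press} is $O(e^{-ck})$. This proves Theorem~\ref{expo}(1).

The same inequality gives $J_k\ge c'e^{2ck}$ uniformly on $K$. If $n=2$, then $J_k$ is comparable to the norm of $d\varphi_k$ on the contact plane, where $d\varphi_k$ preserves area. A continuous area-preserving cocycle on a plane bundle over a compact space is uniformly hyperbolic if its norms grow exponentially, uniformly in the base point (Yoccoz \cite{Yo}; see also \cite[Theorem A]{BG}). So $K$ is hyperbolic. Together with (2) and Lemma~\ref{examples}, this proves Theorem~\ref{expo}(3).

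\section{Smoothness}

In this section $g$ is arbitrary. Choose $\chi\in C_c^\infty(X^\circ;[0,1])$ equal to $1$ on $\{r\le R+1\}$, and put
\[
A(s)=\chi e^{-is\Lambda}\phi,\qquad\Pi_\lambda=1_{[\lambda/8,8\lambda]}(\Lambda),\qquad\mathsf D(s,\lambda)=\|A(s)\Pi_\lambda\| .
\]

\begin{lemma}\label{restart}
There is a $k_0$ such that, for real $k\ge0$, the kernel of
\[
e^{-is\Lambda}\phi-e^{-i(s-k)\Lambda}A(k)
\]
agrees in $\{s-r\ge k+k_0\}$ with a family that is negligible uniformly in $k$.
\end{lemma}

\begin{proof}
The difference equals $-\int_0^ke^{-i(s-s')\Lambda}\,i[\Lambda,\chi]\,e^{-is'\Lambda}\phi\,ds'$. The commutator is microsupported in $\{r\ge R+1\}$. Modulo smoothing operators, write it as $Z_++Z_-$, where $\dot r>0$ on $\WF'(Z_+)$ and the backward geodesics from $\WF'(Z_-)$ miss $\{r\le R\}$.

By Lemma~\ref{out} with time reversed, $\phi e^{is'\Lambda}Z_-^*$ is negligible, and so is its adjoint. By the same lemma, $e^{-i(s-s')\Lambda}Z_+$ is negligible apart from a kernel supported in $s-s'-r<k_0$. The remaining factors are bounded on every Sobolev space.
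\end{proof}

\begin{proposition}\label{term}
For large $k$, with $\lambda=(r+k)/t$ and $k'=k-k_0-1$,
\[
|\pa^\alpha W_k(t,z,w)|\le C\lambda^{C_1(1+|\alpha|)}\,\mathsf D(k',\lambda)+C_N\lambda^{-N}\quad\text{for all }N .
\]
\end{proposition}

\begin{proof}
Write $2\cos(s\Lambda)=e^{-is\Lambda}+e^{is\Lambda}$ for $s>0$. The second term contributes $O(\lambda^{-\infty})$ to $U_k$, since the phase $s^2/2t+s\Lambda$ is nonstationary. By Lemmas~\ref{restart} and~\ref{duhamel}(i), the first contributes the kernel of $m(\Lambda)A(k')$ up to $O(\lambda^{-\infty})$. Here
\[
m(\mu)=(2\pi it)^{-1/2}\int_0^\infty e^{is^2/2t-i(s-k')\mu}\beta_k(s-r)\,ds ,
\]
with $r=r(z)$ treated as a parameter. We have $|m|\le C\lambda^{1/2}$, and $m=O((\lambda+\mu)^{-\infty})$ for $\mu\notin[\lambda/2,2\lambda]$. Each derivative in $t$ or $r$ costs at most $\lambda^2$, as does each derivative of $e^{-ir^2/2t}$. By \eqref{freq} we may insert $\Pi_\lambda$ on the right of $A(k')$. Sobolev embedding in $z$ and $w$ gives the result.
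\end{proof}

\begin{proposition}\label{decay}
Suppose that $\tau_\chi\le\varepsilon$, where $\varepsilon(E)$ decreases to $0$ and $E^{1/2}\varepsilon(E)$ is nondecreasing. Then there are $c$ and $M$ such that, for large $\lambda$, all $s\ge0$ and all $N$,
\[
\mathsf D(s,\lambda)\le2\exp\Big(-\frac{cs}{\lambda\varepsilon(\lambda^2)}\Big)\|\phi\|_\infty+C_N\langle s\rangle^M\lambda^{-N}.
\]
\end{proposition}

\begin{proof}
Let $f$ have $\Lambda$-spectrum in $[\lambda/16,16\lambda]$. Choose $\theta$ with $|\theta|\ge1$ on $[-1,1]$ and $\hat\theta\in C_c^\infty$. A window of length $O(1/\lambda)$ for $\Lambda$ near these frequencies is a bounded window for $H$. So Plancherel's theorem gives
\begin{equation}\label{kato}
\int_0^\lambda\|\chi e^{-is\Lambda}f\|^2ds\le C\lambda^2\int\|\chi\hat\theta(\lambda(\mu+\Lambda))f\|^2d\mu\le C\lambda\varepsilon(\lambda^2)\|f\|^2 .
\end{equation}

By Lemma~\ref{restart}, there is an $s_0$ such that $A(k+s)-\chi e^{-is\Lambda}A(k)$ is negligible for $s\ge s_0$. Let $f=\Pi_\lambda f$ be a unit vector, let $T\le\lambda$, and let $e_k$ denote any term which is $O(\langle k\rangle^M\lambda^{-\infty})$. For $s_0\le s\le T-s_0$,
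\[
\|A(k+T)f\|\le\|A(k+s)f\|+e_k\le\|\chi e^{-is\Lambda}A(k)f\|+e_k .
\]
Average over $s$. By \eqref{freq}, we may apply \eqref{kato} to $A(k)f$, up to an error $e_k$. Taking $T=2s_0+C'\lambda\varepsilon(\lambda^2)$ with $C'$ large, we get
\[
\|A(k+T)f\|\le\tfrac12\|A(k)f\|+e_k .
\]
Iteration finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Each $W_k$ is smooth for $t>0$, so (b) implies (a). By Proposition~\ref{term}, (b) follows from
\begin{equation}\label{wave}
\mathsf D(s,\lambda)=O(\lambda^{-\infty})\quad\text{for }\epsilon\lambda\le s\le\lambda/\epsilon,\ \text{for every }\epsilon>0 .
\end{equation}
Assume (a), and take $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/16,16]$. For large $\lambda$ we have $e^{-is\Lambda}\psi(\Lambda/\lambda)=\int p(t)U(t)\,dt$, where
\[
p(t)=\frac1{2\pi}\int e^{itE-is\sqrt{2E}}\psi(\sqrt{2E}/\lambda)\,dE .
\]
For $s$ as in \eqref{wave}, the phase is stationary only for $t$ in a fixed compact subset of $(0,\infty)$. Away from that set, $p=O((\lambda\langle t\rangle)^{-\infty})$. Near it, $\chi U(t)\phi$ is smooth in $t$, while $p$ contains only frequencies comparable to $\lambda^2$. So $\chi e^{-is\Lambda}\psi(\Lambda/\lambda)\phi=O(\lambda^{-\infty})$. With \eqref{freq} this gives \eqref{wave}.

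If $\tau_\chi=o(1/\log E)$, the function
\[
\varepsilon(E)=E^{-1/2}+\sup_{E'\ge1}\tau_\chi(E')\min\big(1,(E'/E)^{1/2}\big)
\]
satisfies the hypotheses of Proposition~\ref{decay} and is $o(1/\log E)$. This gives \eqref{wave}.

If $\tau_\chi=O(1/\log E)$, then for bounded $r$ and large $k$ we obtain $\mathsf D(k',\lambda)\le C\lambda^{-ct}$, with $c$ independent of $t$. By Proposition~\ref{term}, the series converges in $C^j$ when $t\ge C(j+1)$.

Finally, assume (a). Choose $\theta\in C_c^\infty(\RR)$ with $\hat\theta\ge1_{[0,1]}$. Then $\tau_\chi(E)\le\|\int\theta(t)e^{itE}\chi U(t)\chi\,dt\|$. The operator $\chi U(t)\chi$ is bounded, and it is norm continuous for $t\ne0$ since $U(-t)=U(t)^*$. So the right side tends to zero by the Riemann--Lebesgue lemma.
\end{proof}

\begin{remark}
The two propositions also give a result that is uniform down to $t=0$. Suppose that $\tau_\chi=O(E^{-\delta})$ with $0<\delta\le\frac12$, and let $\kappa>\frac1{2\delta}-1$. Then every derivative of $W_k$ is $O((k/xt)^{-\infty})$ in the region $k\ge(xt)^{-\kappa}$.
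\end{remark}

\section{A degenerate neck}

We now prove Theorem~\ref{neck}. Conjugating by $f^{(n-1)/2}$ and separating variables turns $\Delta$ into the direct sum of the operators $A_\kappa+V_0$. Here $A_\kappa=-\pa_\varrho^2+\kappa^2f^{-2}$, the number $\kappa^2$ runs through the spectrum of the sphere, and $V_0$ is smooth, bounded and flat at $0$. Put $Q=\kappa^2(1-f^{-2})$. On each interval $(0,R_1]$,
\begin{equation}\label{Q}
Q'/Q\asymp\varrho^{-a-1},\qquad|Q''|\le CQ'^2/Q .
\end{equation}
For large $\kappa$ define $\ell$ and $\eta=\ell^{a+1}/a$ by $Q(\ell)=\eta^{-2}$. Then
\[
\ell^{-a}\sim2\log\kappa,\qquad Q'(\ell)=\eta^{-3},\qquad Q'\ge c\eta^{-3}\ \text{ on }[\ell,R_1].
\]
Moreover, $\eta^2Q(\ell+\eta y)$ tends to $e^y$ locally uniformly, and it is at most $e^y$ for $-\ell/\eta\le y\le0$. So the potential has a plateau of half-width $\ell$ with edges of width $\eta\ll\ell$.

We use the Liouville--Green estimate \cite[Ch.~6]{Ol} in the following form. Suppose that $p>0$ on an interval, and that
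\begin{equation}\label{LG}
\sup|p'|p^{-3/2}+\int\big(p'^2p^{-5/2}+|p''|p^{-3/2}+|b|p^{-1/2}\big)\le C .
\end{equation}
Then for each solution of $e''+(p+b)e=0$, the quantity $p^{1/2}|e|^2+p^{-1/2}|e'|^2$ varies by at most a bounded factor. Here $b$ may be complex.

\subsection{Upper bound}

\begin{lemma}\label{upper}
$\tau_\chi(E)\le C\big((\log E)^{1-2/a}+(\log E)^{-1-1/a}\big)$.
\end{lemma}

\begin{proof}
We may omit $V_0$. Indeed, let $A=\bigoplus A_\kappa$. A unit vector $u$ in a unit spectral window of $\Delta$ at $\lambda^2$ has $\|(A-\lambda^2)u\|\le C$. Decomposing $u$ into unit windows of $A$ and using Cauchy--Schwarz gives
\[
\|\chi u\|^2\le C\sum_j\langle j\rangle^{-2}\|\chi1_{[\lambda^2+j,\lambda^2+j+1]}(A)\|^2 .
\]

Take $\chi=\chi(\varrho)$ supported in $|\varrho|\le R$. If $\kappa\ge C\lambda$, with $C$ so large that $\kappa^2f^{-2}\ge2\lambda^2$ on $\supp\chi$, then pairing $(A_\kappa-\lambda^2)u$ with $\chi^2u$ gives $\|\chi u\|\le C/\lambda$.

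For the other modes, let $e$ be a real even or odd solution of
\[
e''+pe=0,\qquad p=Q+\mu,\qquad\mu=\lambda^2-\kappa^2 .
\]
The energy $\mathcal E=e'^2+pe^2$ increases on $\varrho>0$. Normalize $e$ by $\mathcal E(\infty)=\lambda$. The spectral density of $A_\kappa$ with respect to $\lambda^2$, in this parity, is then a constant multiple of $e\otimes e$. So it suffices to prove that
\[
\int_0^Re^2\le C(\ell^3/\eta+\eta)+C/\lambda .
\]
If $\kappa\le\lambda/2$, then $p\asymp\lambda^2$ and $e^2\le C/\lambda$. Now let $\lambda/2\le\kappa\le C\lambda$. Fix $R_1>R$ with $p(R_1)\ge\lambda^2/2$, so that $\mathcal Ep^{-1/2}\le C$ at $R_1$.

Let $\varrho_1$ be the least $\varrho\ge\ell$ at which $2p\ge(Q')^{2/3}$, and let the subscript $1$ denote values there. Then $p_1\ge c\eta^{-2}$. Put $\tilde p=\min(p,Q)$, so that $2\tilde p_1\ge(Q_1')^{2/3}$. The ratio $Q/\tilde p$ is nonincreasing on $[\varrho_1,R_1]$. By \eqref{Q}, on that interval,
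\[
Q'\le CQ_1'Q/Q_1\le CQ_1'\tilde p/\tilde p_1\le C\tilde p_1^{1/2}\tilde p .
\]
The integrand in \eqref{LG}, with $b=0$, is therefore at most $C\tilde p_1^{1/2}\tilde p^{-3/2}\tilde p'$, and \eqref{LG} holds. Thus $e^2\le Cp^{-1/2}\le C\eta$ on $[\varrho_1,R_1]$. By monotonicity, $\mathcal E\le Cp_1^{1/2}$ on $[0,\varrho_1]$.

If $\mu\ge\eta^{-2}$, then $\varrho_1=\ell$ and $p\ge p_1/2$ on $[0,\ell]$. So $e^2\le C\eta$ there too. Otherwise let $\varrho_0$ be the zero of $p$, or $0$ if there is none. By parity and convexity, $|e|$ increases on $[0,\varrho_0]$. On $[\varrho_0,\varrho_1]$ we have $e'^2\le\mathcal E$. Hence
\begin{equation}\label{sup}
\sup_{[0,\varrho_1]}|e|\le Cp_1^{-1/4}+Cp_1^{1/4}(\varrho_1-\varrho_0).
\end{equation}
If $|\mu|\le\eta^{-2}$, then $\varrho_1\le\ell+2\eta$ and $p_1\asymp\eta^{-2}$. So \eqref{sup} gives $\int_0^{\varrho_1}e^2\le C\ell^3/\eta$.

If $\mu<-\eta^{-2}$, put $Q_0=Q(\varrho_0)\ge\eta^{-2}$. Then
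\[
Q_1-Q_0=p_1=\tfrac12(Q_1')^{2/3}\le C(Q_1/\eta)^{2/3}\le CQ_1^{2/3}Q_0^{1/3},
\]
so $Q_1\le CQ_0$. By \eqref{Q}, $Q'\ge cQ_1'$ on $[\varrho_0,\varrho_1]$. Hence $\varrho_1-\varrho_0\le Cp_1^{-1/2}$, and \eqref{sup} gives $e^2\le C\eta$.
\end{proof}

With Theorem~\ref{smooth}, this proves the assertions for $a<1$, and the lower bound on the gain of derivatives for $a=1$.

\subsection{Outgoing states}
Fix a large $R_1$ and an integer $N$. Put $\mu=\zeta^2/\ell^2$ with $|\zeta-\pi/2|\le1$. On $[R_1,R_1+1]$ the equation
\[
e''+(Q-V_0+\mu)e=0
\]
has an outgoing WKB solution
\[
Q^{-1/4}\exp\Big(i\int_{R_1}^\varrho\sqrt Q\Big)\Big(1+\sum_{j=1}^N\kappa^{-j}b_j(\varrho,\mu)\Big),
\]
with $b_j$ polynomial in $\mu$. Let $e$ be the exact solution with the same Cauchy data at $R_1$. It is holomorphic in $\zeta$, and it differs from the WKB solution by $O(\kappa^{-N})$ in $C^1[R_1,R_1+1]$.

\begin{lemma}\label{res}
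For large $\kappa$ there is a $\zeta$ with $e'(0)=0$ and $|\Im\mu|\le C\ell^{a-2}$, where $C$ is independent of $N$. For this solution $\int_0^\ell|e|^2\ge c\eta^2$.
\end{lemma}

\begin{proof}
Put $\epsilon=\eta/\ell$. Since $Q(2\ell)\ge\kappa^c$, we have $\int_\ell^{R_1}Q^{-1/2}\le2\ell\eta$. So $\int_\ell^{R_1}|\mu-V_0|Q^{-1/2}=O(\epsilon)$. By the preceding proof with $\mu=0$, \eqref{LG} holds on $[\ell,R_1]$ with $p=Q$ and $b=\mu-V_0$. Thus $|e|\le CQ^{-1/4}$ and $|e'|\le CQ^{1/4}$ there. Since $(\Im\bar ee')'=-(\Im\mu)|e|^2$, the flux $\Im\bar ee'$ is $1+o(1)$ at $\ell$.

The function $E(y)=\eta^{-1/2}e(\ell+\eta y)$ therefore has bounded Cauchy data and flux $1+o(1)$ at $y=0$. In particular $|E|\ge c$ near $y=0$, which gives the last assertion. On $[-1/\epsilon,0]$ it solves
\[
E''+\epsilon^2\zeta^2E=-bE,\qquad|b|\le e^y+O(\ell^\infty).
\]
By variation of constants, write
\[
E=\alpha\,\frac{\sin\epsilon\zeta y}{\epsilon\zeta}+\beta\cos\epsilon\zeta y,\qquad E'=\alpha\cos\epsilon\zeta y-\beta\epsilon\zeta\sin\epsilon\zeta y .
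\]
Then $|\alpha'|+|\beta'|\le C\langle y\rangle^2|b|(|\alpha|+|\beta|)$, so $\alpha$ and $\beta$ are uniformly bounded.

At any fixed point $y=-y_0$ the flux is still $1+o(1)$, and it equals $\Im\bar\beta\alpha+o(1)$. So $|\alpha(-y_0)|\ge c$ for large $\kappa$, with $c$ independent of $y_0$. For large $y_0$ the variation of $\alpha$ on $[-1/\epsilon,-y_0]$ is less than $c/2$. Hence $|\alpha(-1/\epsilon)|\ge c/2$.

The condition $e'(0)=0$ reads
\[
\cos\zeta+\epsilon\zeta\,\frac{\beta(-1/\epsilon)}{\alpha(-1/\epsilon)}\sin\zeta=0,
\]
and the quotient is bounded and holomorphic in $\zeta$. By Rouch\'e's theorem there is a root $\zeta=\pi/2+O(\epsilon)$. For this root $|\Im\mu|\le C\epsilon/\ell^2\le C\ell^{a-2}$.
\end{proof}

\subsection{Failure of smoothness}
Let $a\ge1$ and fix $t>0$. Put $\Phi=f^{-(n-1)/2}e(|\varrho|)Y_\kappa$, where $Y_\kappa$ is a normalized spherical harmonic. Then $H\Phi=E_\kappa\Phi$ on $|\varrho|\le R_1+1$, with $E_\kappa=(\kappa^2+\mu)/2$. By Lemma~\ref{res}, $|\Im E_\kappa|\le C\log\kappa$, and $\Im E_\kappa=o(\log\kappa)$ if $a>1$.

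Let $\chi(\varrho)$ equal $1$ on $|\varrho|\le R_1$ and vanish for $|\varrho|\ge R_1+1$. Let $\chi_0(\varrho)$ equal $1$ on $|\varrho|\le1$ and be supported in $|\varrho|<R_1-1$. Then $\|\chi_0\Phi\|\ge c\eta$, while $\|(\chi-\chi_0)\Phi\|=O(\kappa^{-1/2})$. By the WKB form,
\[
[H,\chi]\Phi=Z[H,\chi]\Phi+O(\kappa^{1-N}),
\]
where $Z$ is a fixed pseudodifferential operator microsupported in $\{|\varrho|>R_1-1,\ \dot r>0\}$.

The operators $\chi_0U(t')Z$, $0\le t'\le t$, are uniformly smoothing. Indeed, modulo such operators, $U(t')=\cK[e^{-is\Lambda}](t')$. By Lemma~\ref{out}, $\chi_0e^{-is\Lambda}Z$ is negligible for $s\ge-c$, with $c>0$ small. For $s\le-c/2$ the phase $s^2/2t'-s\Lambda$ is nonstationary.

Duhamel's formula now gives
\[
\chi_0U(t)\chi\Phi=e^{-itE_\kappa}\chi_0\Phi+O(\kappa^{Ct+1-N}).
\]
Choosing $N$ large in terms of $t$, we obtain
\[
\|\chi_0U(t)\chi\Phi\|\ge\tfrac12e^{-t|\Im E_\kappa|}\|\chi\Phi\| .
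\]
On the other hand, $\chi\Phi$ lies in a single angular mode, so $\|\chi\Phi\|_{H^{-m}}\le C\kappa^{-m}\|\chi\Phi\|$. Thus $\chi_0U(t)\chi$ is unbounded from $H^{-m}$ to $L^2$ for all $m>Ct$ if $a=1$, and for all $m>0$ if $a>1$. In particular its kernel is not smooth. Negative times follow by complex conjugation. This completes the proof of Theorem~\ref{neck}.

\end{document}
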